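\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Dk}{\mathfrak{D}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}.\ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

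\begin{document}
\title{Phononic Crystals with Arbitrarily Thin Spectrum\\ and a Sharp Criterion on the Constituent Materials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much of the frequency axis can be covered by the band gaps of a two- or three-dimensional phononic crystal made of two given isotropic materials, and we prove a dichotomy. If the materials have the same shear modulus and the same density, then no arrangement has a gap. In every other case, however small the contrast, the complete gaps can fill any prescribed bounded range of frequencies up to a set of arbitrarily small measure. One smooth inclusion per cell, of arbitrarily small volume fraction, is enough. We also prove that for a generic measurable inclusion in a fixed cell the gaps have upper density one on the half-line. The proof combines a separable deformation of the Lam\'e system, a realization theorem for the higher-order effective operator of a weak microstructure, and a system of insulating walls tuned to different frequencies.
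\end{abstract}

\tableofcontents

\section{Introduction}

Periodic elastic composites, or phononic crystals, are valued for their complete band gaps. These are ranges of frequency in which no wave propagates, whatever its direction or polarization. Filters, vibration shields and waveguides rest on this effect. The underlying design problem is to arrange the available materials so that as many frequencies as possible are stopped. It has been studied extensively by computation, see for example \cite{ES,SJ}, and the usual guideline is that the constituents should differ strongly.

In mathematical terms, let $d=2$ or $3$, let $Y=]0,\ell[^d$, and let $D\subset Y$ be measurable. The inclusions $\bigcup_{n\in\ZZ^d}(D+\ell n)$ have Lam\'e constants $\tilde\lambda,\tilde\mu$ and density $\tilde\rho$. The surrounding matrix has Lam\'e constants $\lambda,\mu$ and density $\rho$. We assume that the densities, the shear moduli, and the bulk moduli $\kappa=\lambda+2\mu/d$ and $\tilde\kappa=\tilde\lambda+2\tilde\mu/d$ are positive. If $\bC$ and $\varrho$ denote the resulting elasticity tensor and density, time-harmonic waves solve
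\begin{equation}\label{lame}
\nabla\cdot(\bC\nabla^s\bu)+\omega^2\varrho\,\bu=0\quad\mbox{in }\RR^d,
\end{equation}
where $\nabla^s$ is the symmetric gradient. Let $\Sigma(D)$ be the set of $\omega\ge0$ such that $\omega^2$ is in the spectrum of \eqref{lame}. It is a union of bands, and the components of its complement in $[0,\infty[$ are the complete gaps.

For $d=2$, Ammari, Kang and Lee \cite{AKL} expanded the bands as $\mu\to\infty$. They reduced the opening of a gap in that limit to an inequality between two eigenvalue problems on $D$. Two questions remain for materials that are given in advance. Which pairs can produce gaps, and how much of the frequency axis can the gaps cover? We show that both are decided by the condition
\begin{equation}\label{crit}
(\mu,\rho)\ne(\tilde\mu,\tilde\rho).
\end{equation}
If \eqref{crit} fails, an elementary argument gives $\Sigma(D)=[0,\infty[$ for every $D$. If it holds, we prove in Theorem \ref{main} that for all $b,\varepsilon>0$ there is a crystal with
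\begin{equation}\label{thin}
|\Sigma(D)\cap[0,b]|<\varepsilon .
\end{equation}
Its inclusion is smooth, is diffeomorphic to a ball, and has volume fraction less than $\varepsilon$. Thus the infimum, over all crystals, of the fraction of $[0,b]$ occupied by bands is either one or zero. In Theorem \ref{generic} we fix the cell and show that under \eqref{crit} a generic measurable inclusion satisfies
$$
\liminf_{b\to\infty}\,b^{-1}|\Sigma(D)\cap[0,b]|=0 .
$$

The existence theorems for gaps in two-phase media that we have found in the literature require a large contrast. We mention \cite{FK,HL} for scalar equations and \cite{AGM,AKL,RCGL} for elasticity. Lipton and Perera \cite{LP} treat three-dimensional elastic crystals at large finite contrast. For photonic crystals, optimization gave complete gaps down to an index contrast of $1.9$ in \cite{Men} and $1.55$ in \cite{Itin}, and Maiwald et al.\ \cite{Mai} predicted on heuristic grounds that there is no threshold. These works concern individual gaps. Spectra of small measure are known in one dimension from the work of Avila \cite{Av}, see also \cite{DFL,EFGL}. Damanik, Fillman and Gorodetski \cite{DFG} carried them to higher dimensions by using separable Schr\"odinger operators. To our knowledge \eqref{thin} was not known for any fixed pair of elastic materials. Recently Ammari, Gao and Qiu \cite{AGQ} obtained generic planar scalar media with infinitely many gaps by inserting thin layers of a gapped medium. We use their insertion argument to pass from Theorem \ref{main} to Theorem \ref{generic}.

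The obstacle to \eqref{thin} is that an inhomogeneous Lam\'e system does not separate. Our proof has three ingredients. First, every constant-coefficient system that is symmetric under the coordinate reflections has a separable deformation, in which each derivative is replaced by a one-dimensional Dirac operator. This is modelled on Witten's deformation of the de Rham complex \cite{Wi}, and the idea of \cite{DFG} applies to it. The deformed system is not an elastic medium. Second, we show that weak variations of the local volume fraction can imitate any sufficiently small real self-adjoint differential perturbation, to any order of accuracy and at any $d$ prescribed frequencies. This is the core of the paper. Third, we let the $j$-th prescribed frequency vary slowly with $x_j$. Nearly every frequency then meets insulating walls in all $d$ directions.

Section 2 collects preliminary material. Section 3 proves the realization theorem. Section 4 uses it to construct media with gaps at $d$ prescribed frequencies. The main theorems are proved in Section 5.

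\section{Preliminaries}

We first rewrite \eqref{lame} as a first-order system. We then recall the homogenization results that allow us to work with graded mixtures, and we study the Green's tensor of a homogeneous mixture. The last subsection shows that insulating walls make the bands exponentially narrow.

\subsection{First-order formulation}

Let $\VV$ be the direct sum of the space of symmetric $d\times d$ matrices and of $\RR^d$. We complexify it without changing notation. The superscripts $T$ and $*$ denote the transpose and the adjoint, $\xi^2=\xi\cdot\xi$ for $\xi\in\CC^d$, and $\sD=-i\nabla$. For $U=(\sigma,\bu)$ set
$$
\Acal U=(\nabla^s\bu,\,-\nabla\cdot\sigma),\qquad M=\operatorname{diag}(\bC^{-1},\varrho).
$$
The operator $\Acal$ is real and self-adjoint. For $\omega>0$, equation \eqref{lame} is equivalent to $\Acal U=\omega MU$, with $\sigma=\omega^{-1}\bC\nabla^s\bu$. By a {\it medium} we mean a periodic isotropic $M$ whose moduli and density lie between those of the two materials. We write $\Sigma(M)$ for its frequency spectrum.

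By Floquet theory \cite{Ku}, $\Sigma(M)$ is the union of the ranges of the band functions $\omega_j(\alpha)$, where $\alpha$ is the quasi-momentum. A number $\omega>0$ belongs to $\Sigma(M)$ exactly when $\Acal-\omega M$ has no bounded inverse on $L^2(\RR^d)$. This happens exactly when there is a Bloch wave, that is, a nonzero quasi-periodic solution of $\Acal U=\omega MU$. Norms of quasi-periodic functions are taken over one cell. Korn's inequality $\|\nabla\bu\|^2\le2\|\nabla^s\bu\|^2$ shows that Bloch waves with $0<\omega\le b$ satisfy
\begin{equation}\label{energy}
\|\sigma\|+\|\nabla\bu\|\le C\|\bu\|,
\end{equation}
with $C$ independent of the medium and its period. By the min-max principle, at most $CR^d$ bands meet $[0,b]$ if the period is $R\ge1$. Also, $\omega_j(\alpha)$ is Lipschitz in $\alpha$, uniformly over all media.

\subsection{Graded mixtures}

For $0\le\theta\le1$, let $M^\theta$ be the homogeneous isotropic medium with density $(1-\theta)\rho+\theta\tilde\rho$ and moduli given by
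\begin{equation}\label{HS}
\frac1{\mu^\theta+\mu_*}=\frac{1-\theta}{\mu+\mu_*}+\frac{\theta}{\tilde\mu+\mu_*},\qquad
\frac1{\kappa^\theta+\kappa_*}=\frac{1-\theta}{\kappa+\kappa_*}+\frac{\theta}{\tilde\kappa+\kappa_*}.
\end{equation}
Here $\mu_*,\kappa_*>0$ are the Hashin--Shtrikman constants of the matrix. Their values play no role. The lamination formula of Francfort and Murat \cite{FM}, which requires no ordering of the phases, shows that \eqref{HS} is the $H$-limit of mixtures in which the inclusion material has volume fraction $\theta$.

\begin{lem}\label{relax}
{\rm(i)} Let $\theta(x)\in[0,1]$ be continuous and $\ell$-periodic. There are domains $D_n\Subset Y$, with $\overline{D_n}$ diffeomorphic to a closed ball, such that $|D_n|\to\int_Y\theta$ and each band function of $D_n$ converges uniformly to that of $M^{\theta(x)}$.

{\rm(ii)} If $D_n,D\subset Y$ are measurable and $|D_n\triangle D|\to0$, then each band function of $D_n$ converges uniformly to that of $D$.

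In both cases $\limsup|\Sigma(D_n)\cap[0,b]|\le|\Sigma\cap[0,b]|$, where $\Sigma$ is the limiting spectrum.
\end{lem}

\pf We use the standard properties of $H$-convergence \cite{Al}. It is local, metrizable, independent of boundary conditions, and implied by convergence in measure. Together with weak-$*$ convergence of the densities, it implies convergence of $\omega_j(\alpha)$ for each $j$ and $\alpha$. The convergence is uniform in $\alpha$ by the Lipschitz bound. This gives (ii). Approximating $\theta$ by step functions gives (i) with measurable sets $D_n$. Any measurable subset of $Y$ can be approximated in measure by finitely many disjoint closed balls. Joining these by thin tubes along a tree and rounding the corners gives the required shape. The last assertion follows because only boundedly many bands meet $[0,b]$. \qed

\subsection{Green's tensor}

In this subsection and in Sections 3 and 4 we assume \eqref{crit} and fix $\theta_0\in]0,1[$. Let $M_0=M^{\theta_0}$, with tensor $\bC_0$ and moduli $\lambda_0,\mu_0,\kappa_0$. We choose the units of mass and length so that $\mu_0=1$ and $M_0$ has density $1$. Then $c_L=\sqrt{\lambda_0+2}>1$. Set
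$$
P_0=\Acal-\omega M_0,\qquad V(t)=M^{\theta_0+t}-M_0,\qquad J=V'(0).
$$
The matrix $J$ is scalar on each of the three isotropic components of $\VV$. Let $J_1$ be its value on trace-free matrices and $J_2$ its value on vectors. By \eqref{HS}, $J_1\ne0$ exactly when $\mu\ne\tilde\mu$, and $J_2\ne0$ exactly when $\rho\ne\tilde\rho$.

Call $\eta\in\CC^d\setminus\{0\}$ {\it null} if $\eta^2=0$. We define an integer $m$, a subspace $\WW\subset\VV$, and vectors $e_\eta\in\WW$ for null $\eta$, as follows.
\begin{itemize}
\item If $\mu\ne\tilde\mu$, then $m=2$, $\WW$ is the space of trace-free matrices, and $e_\eta=\eta\otimes\eta$.
\item If $\mu=\tilde\mu$, then $m=1$, $\WW=\CC^d$, and $e_\eta=\eta$.
\end{itemize}
In both cases the $e_\eta$ span $\WW$, and $J$ is a nonzero scalar on $\WW$. Let $\Pi$ be the orthogonal projection onto $\WW$. The next lemma says that a wave is determined locally by its component in $\WW$.

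\begin{lem}\label{observe}
There are real constant-coefficient differential operators $X_1,X_2$, whose coefficients are Laurent polynomials in $\omega$, such that $I=X_1P_0+X_2\Pi$.
\end{lem}

\pf Write $\cong$ for equality modulo expressions of the form $X_1P_0U+X_2\Pi U$. If $m=1$, then $\bu\cong0$ and $\sigma\cong\omega^{-1}\bC_0\nabla^s\bu\cong0$. If $m=2$, then $\sigma\cong\sigma_0I$ with $\sigma_0=\operatorname{tr}\sigma/d$. Hence $\omega\bu\cong-\nabla\sigma_0$ and $\nabla^s\bu\cong\omega\sigma_0I/(d\kappa_0)$. With $k=\omega^2/(d\kappa_0)$ we get $\p_i\p_j\sigma_0\cong-k\delta_{ij}\sigma_0$. Therefore $k^2\sigma_0\cong\p_1^2\p_2^2\sigma_0=\p_1\p_2(\p_1\p_2\sigma_0)\cong0$, and so $U\cong0$. \qed

Let $\Acal(\xi)$ be the symbol of $\Acal$, and let $\odot$ be the symmetrized tensor product. Eliminating $\sigma$ gives
\begin{align}
\Gamma(\xi,\omega)&:=\omega\big(\Acal(\xi)-\omega M_0\big)^{-1}
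=\mathcal Z(\xi,\omega)\,\mathbf G(\xi,\omega)\,\mathcal Z(-\xi,\omega)^T-\operatorname{diag}(\bC_0,0),\label{Gamma}\\
\mathbf G(\xi,\omega)&=\frac{I}{\xi^2-\omega^2}+\frac{\xi\xi^T}{\omega^2}\Big(\frac1{\xi^2-\omega^2/c_L^2}-\frac1{\xi^2-\omega^2}\Big),\nonumber
\end{align}
where $\mathcal Z(\xi,\omega)\bv=(i\bC_0(\xi\odot\bv),\,\omega\bv)$. The matrix $\Gamma$ is homogeneous of degree zero and $O(d)$-covariant. It is Hermitian for real arguments, and $\Gamma(-\xi,\omega)=\Gamma(\xi,\omega)^T$. The Taylor coefficients of $\Gamma(\eta+\zeta,\varpi)$ at $(\zeta,\varpi)=0$ have entries in the ring $\Fcal=\CC[\eta,1/\eta^2]$.

We need an algebraic substitute for the Fourier transform on $\Fcal$. For $x\in\RR^d\setminus\{0\}$ put
$$
\phi_0=0,\qquad \phi_1=|x|^{2-d},\qquad \phi_{j+1}=-\frac{|x|^2\phi_j}{2j(2j+2-d)}\quad(j\ge1).
$$
Then $-\Delta\phi_{j+1}=\phi_j$ for $j\ge0$, and $-2j\nabla\phi_{j+1}=x\phi_j$. By the first identity, the formula
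$$
\Lambda_x\big(\mathsf p(\eta)(\eta^2)^{-j}\big)=\mathsf p(\sD)\phi_j(x),\qquad \mathsf p\mbox{ a polynomial},
$$
defines a linear form on $\Fcal$ that vanishes on polynomials. By the second, $\Lambda_x(\p_kf)=-ix_k\Lambda_x(f)$. Applying $\Lambda_x$ to each Taylor coefficient, we obtain
\begin{equation}\label{defg}
\Lambda_x\big(\Gamma(\cdot+\zeta,\varpi)\big)=e^{-i\zeta\cdot x}g(x,\varpi),\qquad g(x,\varpi):=\Lambda_x\big(\Gamma(\cdot,\varpi)\big).
\end{equation}
The matrix $g$ is $O(d)$-covariant, and $g(cx,\varpi)=c^{-d}g(x,c\varpi)$ for $c>0$.

\begin{lem}\label{far}
The function $g(x,\cdot)$ is entire. As $\varpi\to i\infty$,
$$
g(x,\varpi)=\varpi^2\Phi_\varpi(x)\Big[\sum_{\bv}\bz(\hat x,\bv)\bz(\hat x,\bv)^*+O(|\varpi|^{-1})\Big],\qquad \bz(\hat x,\bv)=(-2i\,\hat x\odot\bv,\ \bv).
$$
Here $\hat x=x/|x|$, $\bv$ runs over an orthonormal basis of $\hat x^\perp$, and $\Phi_\varpi(x)$ grows exponentially.
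\end{lem}

\pf The series $\Phi_k=\Lambda_x((\eta^2-k^2)^{-1})=\sum_{j\ge0}k^{2j}\phi_{j+1}$ is the Bessel function of order zero of $k|x|$ if $d=2$. It equals $\cos(k|x|)/|x|$ if $d=3$. Thus $g$ is obtained from \eqref{Gamma} by dropping the constant term, replacing $(\xi^2-k^2)^{-1}$ by $\Phi_k$, and letting $\xi$ act as $\sD$. As $\varpi\to i\infty$, the terms with $\Phi_{\varpi/c_L}$ are exponentially smaller than $\Phi_\varpi$, and $\sD$ acts on $\Phi_\varpi$ as $-\varpi\hat x$ to leading order. The leading term is therefore $\varpi^2\Phi_\varpi\,\mathcal Z(-\hat x,1)(I-\hat x\hat x^T)\mathcal Z(-\hat x,1)^*$. \qed

\subsection{Insulating walls}

Let $M$ have a large period $R$. For $x_*\in\RR$ consider the wall
$$
W(x_*)=\{x:\ \dist(x_j-x_*,R\ZZ)\le\sqrt R\ \mbox{ for some } j\}.
$$
We say that $\omega$ is {\it $\gamma$-screened} if there is an $x_*$, which may depend on $\omega$, such that
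\begin{equation}\label{screen}
\|(\Acal-\omega M)Z\|\ge\gamma\|Z\|
\end{equation}
for all $Z$ in the domain of $\Acal$ with compact support in $W(x_*)$. The proof of the next lemma uses an exponential weight as in \cite{CT}; compare also \cite{AGQ}.

\begin{lem}\label{wall}
Fix $0<a<b$ and $\gamma>0$. The $\gamma$-screened points of $\Sigma(M)\cap[a,b]$ lie in a set of measure at most $CR^de^{-c\sqrt R}$, where $C,c>0$ do not depend on $R$ or $M$.
\end{lem}

\pf Let $U$ be a Bloch wave at such a frequency. Set $\psi=c\,\dist(x,\RR^d\setminus W(x_*))$ and $Z=(e^\psi-1)U$. Inequality \eqref{screen} extends to quasi-periodic functions supported in the wall, by cutting off outside a large cube. If $c$ is small, then
$$
\gamma\|Z\|\le\|[\Acal,e^\psi]U\|\le\tfrac\gamma2\|e^\psi U\|\le\tfrac\gamma2(\|Z\|+\|U\|).
$$
Hence $\|e^\psi U\|\le2\|U\|$. So the norm of $U$ on the unit neighborhood of the hyperplanes $x_j\in x_*+R\ZZ$ is at most $Ce^{-c\sqrt R}\|U\|$. Cut $U$ off near the boundary of $[x_*,x_*+R]^d$ and extend it periodically. The result is an approximate eigenfunction for $\alpha=0$. Thus $\omega$ lies within $Ce^{-c\sqrt R}$ of some $\omega_j(0)\le b+1$, and there are at most $CR^d$ such numbers. \qed

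\section{Effective operators of weak microstructures}

We now perturb the volume fraction $\theta_0$ by a small function that oscillates at a scale $h\ll1$. The aim of this section is to prescribe the resulting effective operator up to an error $O(h^N)$. It is essential that the size $h^p$ of the perturbations we can realize does not depend on $N$.

\subsection{Two-scale expansion}

Fix $0<a<b$ and an integer $N\ge8$. All objects may depend on $h$ and on a parameter $\nu=(\nu_1,\dots,\nu_d)\in[a,b]^d$, whose entries we call {\it nodes}. Let $L=L(h)$ be a multiple of $2\pi h$.

We write $f=O(h^k)$ if $f$ is smooth in $(x,\omega)\in\RR^d\times[a,b]$ and $L$-periodic in $x$, and each of its derivatives is continuous in $(x,\omega,\nu)$ and bounded by $Ch^k$, uniformly in $h$ and $\nu$. All differential operators below have order bounded independently of $h$. Let $\Dk^k$ be the class of operators
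$$
\sum_\beta f_\beta\,(h\sD)^\beta,\qquad f_\beta=O(h^k),
$$
with matrix coefficients. Then $\Dk^k\Dk^{k'}\subset\Dk^{k+k'}$, and $\Dk^k$ is stable under adjoints. A fixed operator of order $r$ belongs to $\Dk^{-r}$.

An operator $\sum f_\beta\sD^\beta$ is {\it negligible} if every $x$-derivative of every $f_\beta$ is bounded by $Ch^N$ whenever $\omega$ is a node. We write $\equiv$ for equality modulo negligible operators. This relation is preserved by conjugation, by adjoints, and by composition with $P_0$ or with elements of $\Dk^0$. Elements of $\Dk^N$ are negligible. So are terms with coefficients $O(1)$ and total degree at least $N$ in $(h\sD,h\omega)$.

Let $t(x,y)=\sum_nt_n(x)e^{in\cdot y}$ be real. The sum is over a fixed finite subset of $\ZZ^d$, and the $t_n=O(h)$ do not depend on $\omega$. We associate with $t$ the $L$-periodic medium
$$
M[t]=M^{\theta_0+t(x,x/h)}=M_0+V(t(x,x/h)).
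$$
Let $V_t$ be the Taylor polynomial of $V$ of degree $N$, evaluated at $t(x,y)$. For $n\ne0$, let $\Gamma_n(\zeta,\varpi)$ be the Taylor polynomial of degree $N$ of $\Gamma(n+\zeta,\varpi)$. Let $\mathbf\Gamma$ act on $f(x)e^{in\cdot y}$ as $\Gamma_n(h\sD,h\omega)$ if $n\ne0$, and as zero if $n=0$. Denoting the mean in $y$ by $\langle\cdot\rangle$, we define the effective operator
\begin{equation}\label{defK}
P[t]=P_0-\omega K(t),\qquad K(t)\varphi=\sum_{k=0}^{N-1}\big\langle V_t(\mathbf\Gamma V_t)^k\varphi\big\rangle .
\end{equation}
It is a real, formally self-adjoint differential operator. The following lemma is a form of the classical two-scale expansion \cite{BLP}.

\begin{lem}\label{twoscale}
For each smooth quasi-periodic $\varphi$ there is a smooth $\Psi$, with the same quasi-momentum, such that
$$
\|(\Acal-\omega M[t])\Psi-P[t]\varphi\|\le Ch^N\|\varphi\|_{H^l}.
$$
The constants $C$ and $l$ do not depend on $h$, $\nu$, $\omega$ or the quasi-momentum.
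\end{lem}

\pf Take $\Psi=\sum_{k=0}^N(\mathbf\Gamma V_t)^k\varphi$, evaluated at $y=x/h$. On the $n$-th mode, $P_0$ acts as $h^{-1}(\Acal(n+h\sD)-h\omega M_0)$. Hence $P_0\mathbf\Gamma=\omega(I-\langle\cdot\rangle)$ up to $h^N$ times a differential operator with bounded coefficients. Up to errors of that kind the sum telescopes:
$$
(P_0-\omega V_t)\Psi=P[t]\varphi-\omega V_t(\mathbf\Gamma V_t)^N\varphi .
$$
The last term and $V(t)-V_t$ are of order $h^{N+1}$. \qed

\subsection{Multiple scattering terms}

Let $\bn=(n_1,\dots,n_7)$ be seven wave vectors. Put $n_8=-(n_1+\dots+n_7)$ and $n_S=\sum_{i\in S}n_i$, and assume $n_S\ne0$ for nonempty proper subsets $S$ of $\{1,\dots,8\}$. Consider the terms of $K(t)$ that contain each of the modes $e^{in_1\cdot y},\dots,e^{in_7\cdot y}$ and $f(x)e^{in_8\cdot y}$ exactly once. They are indexed by the ordered partitions $(I_0,\dots,I_k)$ of $\{1,\dots,8\}$ and have the form
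$$
V^{(|I_k|)}(0)\,\Gamma_{n_{S_k}}\cdots V^{(|I_1|)}(0)\,\Gamma_{n_{S_1}}V^{(|I_0|)}(0),\qquad S_j=I_0\cup\dots\cup I_{j-1},
$$
with $f$ inserted at the block that contains $8$. We call $S_1,\dots,S_k$ the {\it cuts} of the term.

Write $\zeta$ for $h\sD$ on the right of $f$, $\zeta'$ for $h\sD$ on its left, and $\varpi$ for $h\omega$. Throughout this subsection we compute modulo total degree $N$ in $(\zeta',\zeta,\varpi)$. Let $B(\bn)$ be the sum of the above terms. It is a matrix polynomial in $(\zeta',\zeta,\varpi)$ whose coefficients are rational in $\bn$. The denominator of each term is a product of powers of the $n_S^2$ over its cuts. Let $\Scal$ be the complex linear span of all the values $B(\bn)$.

We use the coordinates $\eta_i=n_1+\dots+n_i$, $1\le i\le7$. For a matrix function $F(\zeta,\varpi)$, set $F^\sharp=F(\zeta,\varpi)+F(-\zeta',\varpi)^T$. The ordering $1,2,\dots,8$ and its reverse together contribute $F_0^\sharp$ to $B$, where
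$$
F_0=J\,\Gamma(\eta_7+\zeta,\varpi)\,J\cdots J\,\Gamma(\eta_1+\zeta,\varpi)\,J .
$$
We first separate these two terms from all the others.

\begin{lem}\label{isolate}
For all nonzero $x_1,\dots,x_7\in\RR^d$, the space $\Scal$ contains
$$
\Big[e^{-i\zeta\cdot(x_1+\dots+x_7)}\,J\,g(x_7,\varpi)\,J\cdots J\,g(x_1,\varpi)\,J\Big]^\sharp .
$$
\end{lem}

\pf Let $\mathfrak l$ be a linear form vanishing on $\Scal$, and let $f=\mathfrak l(F_0^\sharp)\in\Fcal^{\otimes7}$. Since $\mathfrak l(B)=0$, the function $-f$ is the sum of the contributions of the other partitions. By \eqref{defg} it suffices to prove that
\begin{equation}\label{kill}
(\Lambda_{x_1}\otimes\dots\otimes\Lambda_{x_7})f=0 .
\end{equation}
Note that $n_S=\sum_ic_i\eta_i$ with $c_i=\mathbf 1_S(i)-\mathbf 1_S(i+1)$. In particular, $n_S=\pm\eta_i$ only if $S$ is $\{1,\dots,i\}$ or its complement.

Suppose $d=3$. The cuts of a term are nested, while $\{1,\dots,i\}$ is never comparable with the complement of $\{1,\dots,j\}$. So each of the other terms lacks one of the denominators $\eta_i^2$. Write $f=\mathsf p/\prod_i(\eta_i^2)^k$ with $k$ large. Let $\mathsf q$ be the product of the $(n_S^2)^k$ over those $S$ for which at least two of the $c_i$ are nonzero. Clearing denominators shows that $\mathsf{pq}$ lies in the ideal generated by $(\eta_1^2)^k,\dots,(\eta_7^2)^k$. This ideal is a complete intersection, hence unmixed. Its zero set is a product of irreducible cones, so the ideal is primary. On this zero set $n_S^2=2\sum_{i<j}c_ic_j\,\eta_i\cdot\eta_j$, so $\mathsf q$ does not vanish identically there. It follows that $\mathsf p$ lies in the ideal. Thus $f$ is a sum of terms, each polynomial in one of the $\eta_i$, and \eqref{kill} follows.

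Suppose $d=2$. Use coordinates $z,z'$ on $\CC^2$ with $\eta^2=zz'$. Then $f$ is a Laurent polynomial in the $z_i$ and $z_i'$. Since $\phi_j$ is a multiple of $|x|^{2j-2}$, the form $\Lambda_x$ annihilates $z^{k}(z')^{k'}$ unless $k<0$ and $k'<0$. So it suffices to show that $f$ contains no monomial whose fourteen exponents are all negative. Expand every term in the region
$$
|z_1|\ll\dots\ll|z_7|,\qquad |z_7'|\ll\dots\ll|z_1'| .
$$
A negative power of $z_1$ requires a cut with $n_S=\pm\eta_1$. Then $\{1\}$ is the first or the last block. A negative power of $z_i'$ requires a cut whose first nonzero coefficient is $c_i$, that is, a cut separating $\{1,\dots,i\}$ from $i+1$. If all these conditions hold, the partition is $1,2,\dots,8$ or its reverse. Hence the other terms produce no such monomial. \qed

\begin{lem}\label{complete}
There are a basis of $\operatorname{End}(\WW)$ and, for each element $T$ of this basis, a set $\mathcal J_T$ of $d$ nonnegative integers, all independent of $N$, with the following property. For each $j\in\mathcal J_T$ and each multi-index $\beta$, there is a scalar polynomial $\mathsf p$ such that
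$$
\big[\varpi^j\big(\zeta^\beta+\varpi\,\mathsf p(\zeta,\varpi)\big)T\big]^\sharp\in\Scal .
$$
\end{lem}

\pf Let $\mathcal L$ be the span of the matrices
$$
H(\varpi)=J\,g(x_3,\varpi)\,J\,g(x_2,\varpi)\,J\,g(x_1,\varpi)\,J,\qquad x_1+x_2+x_3=0,\quad x_i\ne0 .
$$
We claim that there is an infinite set $\mathcal J$, independent of $N$, such that $\varpi^je_\eta e_\eta^T\in\mathcal L$ for all $j\in\mathcal J$ and all null $\eta$.

The space $\mathcal L$ is invariant under $O(d)$ and under dilations of $\varpi$. We may therefore assume that $\eta=(1,i)$ or $(1,i,0)$. Put $e=e_\eta$. Rotations of the first two coordinates act on the range of $J$ with weights between $-m$ and $m$. The extreme weights occur only on $e$ and $\bar e$. Taking an extreme Fourier component of $H$ under these rotations shows that $(\bar e^TH\bar e)\,ee^T\in\mathcal L$. By dilation, each Taylor term of this function lies in $\mathcal L$. It remains to find a triangle for which the entire function $\bar e^TH(\varpi)\bar e$ is not a polynomial.

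Take the triangle in the plane of the first two coordinates and apply Lemma \ref{far}. If $d=3$, the vectors $\bz$ polarized normally to this plane do not contribute, because they are orthogonal to $e$ and $\bar e$ and are not coupled by $J$ to the others. For the in-plane polarization $\bv=\hat x^\perp$, both $\bar e^T\bz$ and $\bz^*\bar e$ are nonzero. Moreover,
$$
\bz(\hat x,\hat x^\perp)^*J\,\bz(\hat x',\hat x'^\perp)=2J_1\cos2\vartheta+J_2\cos\vartheta,
$$
where $\vartheta$ is the angle between $x$ and $x'$. Since $(J_1,J_2)\ne0$, the two factors of this form are nonzero for a generic triangle. Then $\bar e^TH\bar e$ grows exponentially, and the claim follows.

In Lemma \ref{isolate}, let $(x_1,x_2,x_3)$ and $(x_5,x_6,x_7)$ be triangles and let $x_4=x$. The expression there becomes $[e^{-i\zeta\cdot x}H'g(x,\varpi)H]^\sharp$, which is bilinear in $(H',H)$. By the claim,
\begin{equation}\label{sandwich}
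\big[\varpi^{j+j'}e^{-i\zeta\cdot x}\big(e_{\eta'}^T\,g(x,\varpi)\,e_\eta\big)\,e_{\eta'}e_\eta^T\big]^\sharp\in\Scal
\end{equation}
for all $j,j'\in\mathcal J$ and all null $\eta,\eta'$. By Lemma \ref{far}, the leading coefficient of $e_{\eta'}^Tg\,e_\eta$ as $\varpi\to i\infty$ is a nonzero multiple of
$$
\big[(\eta\cdot\hat x)(\eta'\cdot\hat x)\big]^{m-1}\big[\eta\cdot\eta'-(\eta\cdot\hat x)(\eta'\cdot\hat x)\big].
$$
The second factor is not identically zero. Otherwise, averaging over the sphere would give $\eta\cdot\eta'=0$, and a product of two nonzero linear forms would vanish. Hence $e_{\eta'}^Tg\,e_\eta$ is not identically zero, and its Taylor series has the form $\varpi^{j_0}(f(x)+O(\varpi))$ with $f\ne0$ on an open set.

As $x$ ranges over this set, the truncated exponentials $e^{-i\zeta\cdot x}$ span all polynomials in $\zeta$ of degree less than $N$. Thus \eqref{sandwich} gives the assertion for $T=e_{\eta'}e_\eta^T$ and every exponent $j+j'+j_0$. These matrices span $\operatorname{End}(\WW)$, so we may choose the basis among them. \qed

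\subsection{Realization of a prescribed operator}

Choose a finite family $\mathcal C$ of tuples $\bn\in(\ZZ^d)^7$ with two properties. The values $B(\bn)$, $\bn\in\mathcal C$, span $\Scal$. The coordinates of all these tuples satisfy no nontrivial linear relation with integer coefficients of modulus at most $8$. Such a family can be built one tuple at a time, since each step only requires an integer point in a nonempty Zariski open set.

Let $\mathcal N$ consist of the vectors $n_1,\dots,n_7$ of all these tuples, together with all their images under coordinate reflections. For an integer $q\ge1$, define the {\it carrier}
$$
t_0(y)=h^q\sum_{n\in\mathcal N}e^{in\cdot y}.
$$
A {\it signal} is a function
$$
s(x,y)=\sum_{\bn\in\mathcal C}s_{\bn}(x)\,e^{-i(n_1+\dots+n_7)\cdot y}+\mbox{complex conjugate}.
$$
By the choice of $\mathcal C$, a sum of at most seven elements of $\mathcal N$ equals $n_1+\dots+n_7$, with $\bn\in\mathcal C$, only if its summands are $n_1,\dots,n_7$. So the part of $K(t_0+s)$ that is linear in $s$ starts at degree seven in $t_0$. Denote the term of degree seven by $h^{7q}\Bcal s$. If $s=O(h^{8q})$ and $s'=O(h^k)$ are signals with $k\ge8q$, it follows that
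\begin{equation}\label{linearize}
K(t_0+s+s')-K(t_0+s)-h^{7q}\Bcal s'\in\Dk^{k+8q}.
\end{equation}
If $\sum c_{\bn}B(\bn)=F^\sharp$ and $s_{\bn}=c_{\bn}f(x)$ with $f=O(1)$, then the definition of $B$ gives
\begin{equation}\label{action}
\Bcal s\equiv X+X^T+\overline X+X^*,\qquad X=f(x)F(h\sD,h\omega).
\end{equation}
Let $j_*$ be the largest element of the sets $\mathcal J_T$.

\begin{lem}\label{linear}
Let $E=\Pi E\Pi\in\Dk^k$ be real and formally self-adjoint, with $k\ge j_*$. Then there is a signal $s=O(h^{k-j_*})$ such that $\Bcal s\equiv E$.
\end{lem}

\pf Write $E=\sum_{\beta,T}f_{\beta,T}(x,\omega)\,T(h\sD)^\beta$. Terms with $|\beta|\ge N$ are negligible. We interpolate each remaining $f_{\beta,T}$ at the nodes by a sum $\sum_{j\in\mathcal J_T}c_{\beta,T,j}(x)\omega^j$. To do so, match the divided differences at $\nu_1,\dots,\nu_i$ for $i=1,\dots,d$. The determinant of this linear system is, up to sign, a Schur polynomial in $\nu$. It is therefore nonzero on $[a,b]^d$, even where nodes coincide. Hence $c_{\beta,T,j}=O(h^k)$.

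Apply \eqref{action} with the $F$ of Lemma \ref{complete} and with $f=\frac14h^{-j}c_{\beta,T,j}$, and add the resulting signals. We obtain $s=O(h^{k-j_*})$ with $\Bcal s\equiv E+E'$. The remainder $E'$ comes from the terms $\varpi\mathsf p$. So $E'=\Pi E'\Pi\in\Dk^{k+1}$, and $E'$ is real and formally self-adjoint. Repeat the construction until the remainder lies in $\Dk^N$. \qed

Let $r$ bound the orders of $X_1$ and $X_2$ in Lemma \ref{observe}. We fix
\begin{equation}\label{pq}
q=2r+j_*+3,\qquad p=16q .
\end{equation}
These integers do not depend on $N$.

\begin{thm}\label{realize}
Let $Q$ be real and formally self-adjoint, with $Q-P[t_0]\in\Dk^p$. Then there are a signal $s=O(h^{8q})$ and a real operator $\Tcal\in I+\Dk^q$ such that
$$
\Tcal^*P[t_0+s]\,\Tcal\equiv Q .
$$
\end{thm}

\pf We show by induction on $k\ge p$ that $s$ and $\Tcal$ can be chosen with $\Tcal^*P[t_0+s]\Tcal-Q\equiv E\in\Dk^k$. The theorem follows once $k\ge N$. For $k=p$, take $s=0$ and $\Tcal=I$.

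Suppose the assertion holds for $k$. Replacing $E$ by its real self-adjoint part, we may assume that it is real and formally self-adjoint. Inserting the identity of Lemma \ref{observe} on both sides of $E$ gives
$$
E=P_0\mathcal Y+\mathcal Y^*P_0+E',
$$
where
$$
\mathcal Y=X_1^*E\big(\tfrac12X_1P_0+X_2\Pi\big)\in\Dk^{k-2r-1},\qquad E'=\Pi X_2^*EX_2\Pi\in\Dk^{k-2r}.
$$
Put $\Tcal_1=\Tcal(I-\mathcal Y)\in I+\Dk^q$. Since $\Tcal^*P[t_0+s]\Tcal\in P_0+\Dk^{q-1}$, the choice \eqref{pq} gives
$$
\Tcal_1^*P[t_0+s]\Tcal_1-Q\equiv E'\pmod{\Dk^{k+1}}.
$$
By Lemma \ref{linear}, there is a signal $s'=O(h^{k-2r-7q-j_*})=O(h^{k-8q+3})$ with $\omega h^{7q}\Bcal s'\equiv E'$. Since $k\ge16q$, we have $s'=O(h^{8q})$. By \eqref{linearize},
$$
P[t_0+s+s']\equiv P[t_0+s]-E'\pmod{\Dk^{k+3}}.
$$
Finally, $\Tcal_1^*E'\Tcal_1-E'\in\Dk^{k-2r+q}\subset\Dk^{k+1}$. So $s+s'$ and $\Tcal_1$ satisfy the assertion for $k+1$. \qed

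\section{Media with gaps at prescribed frequencies}

In this section we construct an operator $Q$ that is invertible at most frequencies, and we realize it by Theorem \ref{realize}.

\subsection{A Dirac operator with thin spectrum}

Let $\tau_1=\big(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\big)$ and $\tau_3=\big(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\big)$. For a real function $w$ on $\RR$, consider the self-adjoint operator
$$
\Hcal=-i\tau_1\Big(\frac d{dx}+w(x)\tau_3\Big).
$$
As in \cite{Av,DFL,EFGL}, we concatenate potentials whose gaps cover the range of interest. We give a direct proof because we need a polynomial bound on the period.

\begin{lem}\label{dirac}
Fix $k_*>0$. There is a constant $C_1$ such that, for small $\delta$ and any $L\in[C_1\delta^{-3},2C_1\delta^{-3}]$, the following holds. There are a smooth real $L$-periodic $w$, with $|w^{(j)}|\le C(j)\delta$ for all $j\ge0$, and a set $\mathcal E\subset[-k_*-1,k_*+1]$ of at most $C\delta^{-3}$ points, such that every quasi-periodic eigenvalue of $\Hcal$ in $[-k_*,k_*]$ lies within $e^{-c/\delta}$ of $\mathcal E$.
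\end{lem}

\pf Place in one period $O(\delta^{-1})$ blocks of length $\delta^{-2}$, separated by intervals of length at least one. On the first block let $w=5\delta$. For each $k_j=j\delta/2\in[4\delta,k_*+\delta]$, let $w=2\delta\cos(2k_jx)$ on one further block. Extend $w$ smoothly to the separating intervals by cutoffs. Let $\mathcal E$ be the set of periodic eigenvalues in $[-k_*-1,k_*+1]$. Since $w$ is bounded, $\#\mathcal E\le CL$.

Let $\Hcal\psi=k\psi$ with $\psi\ne0$ quasi-periodic. Since $\tau_3$ anticommutes with $\Hcal$, we may assume $0\le k\le k_*$. For $\psi=(\psi_1,i\psi_2)$, the equation is a real system in $(\psi_1,\psi_2)$. Its real solutions correspond, through $z=\psi_1+i\psi_2$, to solutions of
$$
z'=ikz-w\bar z .
$$
We claim that on one of the blocks there is a function $\Theta$ with
\begin{equation}\label{lyap}
\Theta'\ge\delta|z|^2,\qquad|\Theta|\le2|z|^2 .
\end{equation}
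If $k\le4\delta$, take the first block and $\Theta=-\operatorname{Re}z^2$. Then $\Theta'\ge(10\delta-2k)|z|^2$. Otherwise choose $j$ with $|k-k_j|\le\delta/4$, and put
$$
\Theta=-\operatorname{Re}\big(e^{-2ik_jx}z^2\big)-\frac{\delta}{2k_j}\sin(4k_jx)\,|z|^2 .
$$
Differentiation gives $\Theta'\ge(2\delta-2|k-k_j|-2\delta^2/k_j)|z|^2\ge\delta|z|^2$. This proves the claim.

Let $x_*$ be the midpoint of the block. By \eqref{lyap}, $\Theta'\ge\frac\delta2|\Theta|$. So a positive value of $\Theta$ grows exponentially to the right, and a negative one grows exponentially to the left. Consequently
$$
\delta\int_{x_*-1}^{x_*+1}|z|^2\le\Theta(x_*+1)-\Theta(x_*-1)\le Ce^{-1/(4\delta)}\sup|z|^2 .
$$
Apply this to the real and imaginary parts of $(\psi_1,\psi_2)$. Since $|\psi'|\le C|\psi|$, we have $\sup|\psi|\le C\|\psi\|$. So the norm of $\psi$ on $[x_*-1,x_*+1]$ is at most $e^{-c/\delta}\|\psi\|$. Cutting $\psi$ off near $x_*$ and $x_*+L$ and extending it periodically gives $\dist(k,\mathcal E)\le e^{-c/\delta}$, after decreasing $c$. \qed

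\subsection{A separable deformation}

We now fix
$$
N=3dp+2,\qquad\delta=h^p,
$$
and choose $L$ and $w$ as in Lemma \ref{dirac}, with $L$ a multiple of $2\pi h$. The constant $k_*$ is specified below and does not depend on $h$.

The operator $P[t_0]$ has constant coefficients. Its symbol $P(\xi,\omega)$ is a polynomial in $\xi$, Hermitian for real $\xi$. Let $\sR_j$ be the action on $\VV$ of the reflection $x_j\mapsto-x_j$. The carrier is invariant under these reflections. Therefore $\sR_jP(\xi,\omega)\sR_j$ is obtained from $P(\xi,\omega)$ by changing the sign of $\xi_j$.

Consider functions with values in $\VV\otimes(\CC^2)^{\otimes d}$. Let $\Hcal_j$ be the operator $\Hcal$ acting in the variable $x_j$ and on the $j$-th factor $\CC^2$. The $\Hcal_j$ are self-adjoint and commute, so we may form $P(\Hcal_1,\dots,\Hcal_d,\omega)$. This operator commutes with each involution $\sR_j\otimes\tau_3^{(j)}$.

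Decompose $U\in\VV$ as $\sum_\epsilon U_\epsilon$, where $\epsilon\in\{\pm1\}^d$ and $\sR_jU_\epsilon=\epsilon_jU_\epsilon$. Let $v_\epsilon$ be the standard basis vector of $(\CC^2)^{\otimes d}$ with $\tau_3^{(j)}v_\epsilon=\epsilon_jv_\epsilon$. Then $\iota U=\sum_\epsilon U_\epsilon\otimes v_\epsilon$ is an isometry of $\VV$ onto the space fixed by all the involutions. Define
\begin{equation}\label{defQ}
Q=\iota^*P(\Hcal_1,\dots,\Hcal_d,\omega)\,\iota .
\end{equation}
This is a real, formally self-adjoint differential operator on $\VV$-valued functions, and $\iota Q=P(\Hcal_1,\dots,\Hcal_d,\omega)\iota$.

If $w=0$, then $\Hcal_j=\tau_1^{(j)}\sD_j$. The coefficient of $\xi^\beta$ in $P$ reverses the eigenvalue of $\sR_j$ exactly when $\beta_j$ is odd, so in this case $Q=P[t_0]$. For our $w=O(h^p)$, the first-order part $P_0$ changes by a term $O(h^p)$ of order zero. The rest of $P[t_0]$ is a polynomial in $h\sD$ with bounded coefficients. Hence
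\begin{equation}\label{close}
Q-P[t_0]\in\Dk^p .
\end{equation}

\subsection{Gaps of the realized media}

\begin{thm}\label{family}
For small $h$ there are a compact set $\Gcal\subset[a,b]$ and a continuous function $\theta_\nu(x)$ of $(\nu,x)\in[a,b]^d\times\RR^d$, $L$-periodic in $x$, with the following properties:
\begin{itemize}
\item[{\rm(i)}] $|[a,b]\setminus\Gcal|\le Ch$ and $|\theta_\nu-\theta_0|\le Ch$;
\item[{\rm(ii)}] if $\omega\in\Gcal$ and $\omega$ is one of the nodes $\nu_1,\dots,\nu_d$, then $\omega\notin\Sigma(M^{\theta_\nu})$.
\end{itemize}
\end{thm}

\pf Let $\Gcal$ be the set of $\omega\in[a,b]$ such that, for every $k\in\mathcal E^d$, all eigenvalues of $P(k,\omega)$ have modulus at least $h^{N-1}$. For bounded $k$, the derivative $\p_\omega P(k,\omega)$ differs from $-M_0$ by at most $Ch$. So each ordered eigenvalue decreases in $\omega$ at a rate bounded away from zero. Therefore
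$$
|[a,b]\setminus\Gcal|\le C\delta^{-3d}h^{N-1}=Ch .
$$
By \eqref{close} and Theorem \ref{realize}, we obtain $s$ and $\Tcal$ for the operator \eqref{defQ}. Put $t=t_0+s$ and $\theta_\nu(x)=\theta_0+t(x,x/h)$. Then (i) holds.

Let $\omega\in\Gcal$ be a node, and suppose that $M[t]$ has a Bloch wave $U=(\sigma,\bu)$ at the frequency $\omega$. We work with functions that have the quasi-momentum of $U$. Let $\chi$ be the joint spectral projection of $(\Hcal_1,\dots,\Hcal_d)$ onto $[-k_*,k_*]^d$. It commutes with the involutions, so it preserves the range of $\iota$. Put $f=\iota^*\chi\,\iota(0,\bu)$. By \eqref{energy}, $\|\Hcal_j\iota(0,\bu)\|\le C\|\bu\|$, with $C$ independent of $k_*$ once $|w|\le1$. We fix $k_*$ so large that this implies $\|f\|\ge\frac12\|\bu\|$. Since $\chi$ does not act on the factor $\VV$, the $\sigma$-component of $f$ is zero. Thus
\begin{equation}\label{mass}
\langle U,f\rangle=\|f\|^2\ge c\|U\|^2 .
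\end{equation}

By Lemma \ref{dirac}, every joint eigenvalue $k$ on the range of $\chi$ lies within $Ce^{-c/\delta}$ of $\mathcal E^d$. Hence $\|P(k,\omega)^{-1}\|\le2h^{1-N}$ for small $h$. By the spectral theorem we can solve $Q\varphi=f$ with $\iota\varphi$ in the range of $\chi$ and $\|\varphi\|\le2h^{1-N}\|f\|$. On the range of $\chi$, every Sobolev norm is bounded by a constant times the $L^2$ norm, uniformly in $h$. This is because the $\Hcal_j$ are bounded there and the derivatives of $w$ are bounded.

Let $\Tcal'=\sum_{k<N}(I-\Tcal^*)^k$. Then $\Tcal'\in I+\Dk^q$ and $\Tcal'\Tcal^*\equiv I$, so $P[t]\Tcal\equiv\Tcal'Q$. Lemma \ref{twoscale}, applied to $\Tcal\varphi$, gives $\Psi$ with
$$
\|(\Acal-\omega M[t])\Psi-f\|\le\|(\Tcal'-I)f\|+Ch^Nh^{1-N}\|f\|\le Ch\|f\| .
$$
But $U$ is orthogonal to $(\Acal-\omega M[t])\Psi$. Hence $|\langle U,f\rangle|\le Ch\|U\|\,\|f\|$, which contradicts \eqref{mass} for small $h$. \qed

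\section{Criterion for thin spectrum}

We can now prove the main result.

\begin{thm}\label{main}
Let $d=2$ or $3$, and consider two isotropic materials with positive shear moduli, bulk moduli and densities.
\begin{itemize}
\item[{\rm(i)}] If $\mu=\tilde\mu$ and $\rho=\tilde\rho$, then $\Sigma(D)=[0,\infty[$ for every measurable $D$.
\item[{\rm(ii)}] Otherwise, for all $b,\varepsilon>0$ there are a cell $Y=]0,\ell[^d$ and a smooth domain $D\Subset Y$, with $\overline D$ diffeomorphic to a closed ball, such that
$$
|D|<\varepsilon|Y|\qquad\mbox{and}\qquad|\Sigma(D)\cap[0,b]|<\varepsilon .
$$
Moreover, $D$ can be chosen so that every point of $[0,b]$ lies within $\varepsilon$ of $\Sigma(D)$.
\end{itemize}
\end{thm}

\pf In case (i), let $\bu=\bv e^{i\xi\cdot x}$ with $\bv\cdot\xi=0$ and $\mu\xi^2=\rho\omega^2$. Since $\nabla\cdot\bu=0$, we have $\bC\nabla^s\bu=2\mu\nabla^s\bu$ everywhere. So $\bu$ is a Bloch wave, whatever $\lambda$, $\tilde\lambda$ and $D$ may be.

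In case (ii), we may assume $\varepsilon<\min(1,b)$. Take $\theta_0=\varepsilon/2$ and $a=\varepsilon/4$. Fix $h$ so small that Theorem \ref{family} holds with $|[a,b]\setminus\Gcal|<\varepsilon/4$ and $\theta_\nu<\varepsilon$. The set of pairs $(\omega,\nu)$ such that $\omega\in\Gcal$ and $\omega$ is a node of $\nu$ is compact. On this set $\Acal-\omega M^{\theta_\nu}$ is invertible and depends norm-continuously on $(\omega,\nu)$. So there is $\gamma>0$ such that, for all these pairs,
\begin{equation}\label{frozen}
\|(\Acal-\omega M^{\theta_\nu})Z\|\ge2\gamma\|Z\| .
\end{equation}

Let $\Omega$ be a continuous $1$-periodic function on $\RR$ with range $[a,b]$. For a large multiple $R$ of $L$, define the $R$-periodic medium
$$
M_R(x)=M^{\theta_{\nu(x)}(x)},\qquad\nu(x)=\big(\Omega(x_1/R),\dots,\Omega(x_d/R)\big).
$$
We claim that for large $R$ every $\omega\in\Gcal$ is $\gamma$-screened in $M_R$.

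Choose $x_*$ with $\Omega(x_*/R)=\omega$. Take a partition of unity $\sum\chi_i^2=1$ whose supports have diameter at most $\sqrt R$ and for which $\sum|\nabla\chi_i|^2\le C/R$. Suppose that the support of $\chi_i$ meets $W(x_*)$. Then it lies within $2\sqrt R$ of a point $x^i$ that has one coordinate in $x_*+R\ZZ$. So $\omega$ is a node of $\nu^i=\nu(x^i)$. On this support, $M_R-M^{\theta_{\nu^i}}$ tends to zero as $R\to\infty$, uniformly in $i$ and $\omega$. For $Z$ supported in $W(x_*)$, inequality \eqref{frozen} gives
$$
(2\gamma-o(1))\|\chi_iZ\|\le\|\chi_i(\Acal-\omega M_R)Z\|+C\big\||\nabla\chi_i|Z\big\| .
$$
Taking $\ell^2$ norms in $i$ proves the claim.

By Lemma \ref{wall}, $|\Sigma(M_R)\cap\Gcal|\to0$. Thus $|\Sigma(M_R)\cap[0,b]|<3\varepsilon/4$ for large $R$. Furthermore, $M_R$ is uniformly within $Ch$ of $M_0$. By the min-max principle, its band functions differ from those of $M_0$ by a factor between $1-Ch$ and $1+Ch$. The bands of $M_0$ cover $[0,\infty[$. So, if $h$ was chosen small enough, every point of $[0,b]$ is within $\varepsilon/2$ of $\Sigma(M_R)$. Lemma \ref{relax}(i), with $\ell=R$, now provides $D$. \qed

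The last assertion of (ii) shows that the gaps can be made as numerous as we wish. The theorem also allows any finitely many frequencies $\omega^{(1)},\dots,\omega^{(n)}>0$ to be stopped at once. Indeed, if $b\ge2\max_i\omega^{(i)}$, the factors $c\in[1,2]$ with $c\,\omega^{(i)}\in\Sigma(D)$ form a set of measure less than $\varepsilon/\omega^{(i)}$. For small $\varepsilon$ some $c$ avoids all these sets, and we dilate the crystal by $c$.

We finally fix the cell $Y=]0,1[^d$. Let $\mathcal X$ be the complete metric space of its measurable subsets, modulo null sets, with the distance $|D\triangle D'|$.

\begin{thm}\label{generic}
Assume \eqref{crit}. For all $D$ in a dense $G_\delta$ subset of $\mathcal X$,
$$
\liminf_{b\to\infty}\frac{|\Sigma(D)\cap[0,b]|}{b}=0 .
$$
In particular, these crystals have infinitely many complete gaps.
\end{thm}

\pf Let $\mathcal X_n$ be the set of $D$ such that $|\Sigma(D)\cap[0,b]|<b/n$ for some $b>n$. It is open by Lemma \ref{relax}(ii). By Baire's theorem it suffices to prove that it is dense. We use the thin-layer insertion of \cite{AGQ}.

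Theorem \ref{main} gives a two-phase medium $M_*$, of some period $\ell$, and a compact set $\Gcal\subset\,]0,1]\setminus\Sigma(M_*)$ with $|\Gcal|>1-1/(2n)$. The inverse of $\Acal-\omega M_*$ is bounded uniformly for $\omega\in\Gcal$. Given $D\in\mathcal X$, dilate its crystal by a large multiple $R$ of $\ell$, and replace the medium by $M_*$ in the wall $W(0)$. Every $\omega\in\Gcal$ is then $\gamma$-screened, with $\gamma$ independent of $R$. By Lemma \ref{wall}, the new spectrum has measure less than $1/n$ in $[0,1]$ when $R$ is large. Scaling back to the unit cell multiplies the frequencies by $R$. We obtain $D_R\in\mathcal X_n$ with $|D_R\triangle D|\le2d/\sqrt R$.

The last assertion holds because $\Sigma(D)$ is closed and unbounded and contains no half-line. \qed

\section{Conclusion}

We have determined which pairs of isotropic materials can form a phononic crystal with complete band gaps, in two and three dimensions. The only obstruction is the shear wave that passes unscattered when the shear moduli and the densities both agree. For every other pair, the gaps can cover all but an arbitrarily small part of any bounded range of frequencies. The total length of the gaps is therefore not limited by the contrast.

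The construction does not yield practical designs. Its cells are very large compared with the wavelength, and we have not estimated their size. The individual gaps are narrow, as the min-max principle forces them to be at low contrast. High contrast, the regime analyzed in \cite{AKL}, is still needed for gaps of large relative width. It would be interesting to know how small the cell can be for a given contrast and a given $\varepsilon$ in \eqref{thin}.

\begin{thebibliography}{99}

\bibitem{Al} G. Allaire, {\it Shape Optimization by the Homogenization Method}, Springer, New York, 2002.

\bibitem{AGQ} H. Ammari, Y. Gao and J. Qiu, The Maxwell Bethe--Sommerfeld problem I. Thin-layer induction and results for planar TE modes, arXiv:2611.20188.

\bibitem{AKL} H. Ammari, H. Kang and H. Lee, Asymptotic analysis of high-contrast phononic crystals and a criterion for the band-gap opening, Arch. Ration. Mech. Anal. 193 (2009), 679--714; arXiv:math/0610018.

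\bibitem{Av} A. Avila, On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators, Comm. Math. Phys. 288 (2009), 907--918.

\bibitem{AGM} A. \'Avila, G. Griso and B. Miara, Bandes phoniques interdites en \'elasticit\'e lin\'earis\'ee, C. R. Math. Acad. Sci. Paris 340 (2005), 933--938.

\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou, {\it Asymptotic Analysis for Periodic Structures}, North-Holland, Amsterdam, 1978.

\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{DFG} D. Damanik, J. Fillman and A. Gorodetski, Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum, arXiv:1809.02720.

\bibitem{DFL} D. Damanik, J. Fillman and M. Luki\'c, Limit-periodic continuum Schr\"odinger operators with zero measure Cantor spectrum, arXiv:1508.04696.

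\bibitem{ES} E. N. Economou and M. Sigalas, Stop bands for elastic waves in periodic composite materials, J. Acoust. Soc. Am. 95 (1994), 1734--1740.

\bibitem{EFGL} B. Eichinger, J. Fillman, E. Gwaltney and M. Luki\'c, Limit-periodic Dirac operators with thin spectra, arXiv:2203.12650.

\bibitem{FK} A. Figotin and P. Kuchment, Band-gap structure of spectra of periodic dielectric and acoustic media. I. Scalar model, SIAM J. Appl. Math. 56 (1996), 68--88.

\bibitem{FM} G. A. Francfort and F. Murat, Homogenization and optimal bounds in linear elasticity, Arch. Ration. Mech. Anal. 94 (1986), 307--334.

\bibitem{HL} R. Hempel and K. Lienau, Spectral properties of periodic media in the large coupling limit, Comm. Partial Differential Equations 25 (2000), 1445--1470.

\bibitem{Itin} A. Itin, Packing the Bragg sphere: complete three-dimensional photonic band gaps at the refractive index of polymers (1.55), arXiv:2611.32789.

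\bibitem{Ku} P. Kuchment, {\it Floquet Theory for Partial Differential Equations}, Birkh\"auser, Basel, 1993.

\bibitem{LP} R. Lipton and R. Perera, Bloch spectra for high contrast elastic media, arXiv:2110.08405.

\bibitem{Mai} L. Maiwald, T. Sommer, M. Schulz, M. Eich and A. Yu. Petrov, The limits for complete photonic bandgaps in low-contrast media, arXiv:1909.09521.

\bibitem{Men} H. Men, K. Y. K. Lee, R. M. Freund, J. Peraire and S. G. Johnson, Robust topology optimization of three-dimensional photonic-crystal band-gap structures, Opt. Express 22 (2014), 22632--22648.

\bibitem{RCGL} Y. Ren, B. Chen, Y. Gao and P. Li, Subwavelength phononic bandgaps in high-contrast elastic media, arXiv:2503.21181.

\bibitem{SJ} O. Sigmund and J. S. Jensen, Systematic design of phononic band-gap materials and structures by topology optimization, Philos. Trans. R. Soc. Lond. A 361 (2003), 1001--1019.

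\bibitem{Wi} E. Witten, Supersymmetry and Morse theory, J. Differential Geom. 17 (1982), 661--692.

\end{thebibliography}
\end{document}
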